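\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1:} #2\par}
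\let\phi\varphi

\begin{document}

\title[Geometric normality in large characteristic]{Geometric normality of varieties with nef anticanonical divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a regular projective variety $X$ with $-K_X$ nef is geometrically normal over $H^0(X,\cO_X)$, provided that the characteristic exceeds a bound depending only on $\dim X$. The same holds for $\eps$-lc pairs and for log canonical pairs of bounded index, with a bound depending also on $\eps$ or on the index. In particular, in large characteristic the general fibres of terminal Mori fibre spaces and of Iitaka fibrations of good minimal models are normal varieties.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mathcal X\to S$ be a fibration between smooth varieties of characteristic $p>0$. Its generic fibre $X$ is regular, but the field $K=K(S)$ is imperfect, and $X\otimes_K\ol K$ may be non-normal or even non-reduced. The general fibre then has the same defect. This happens even for Mori fibre spaces and Iitaka fibrations, where it obstructs induction on dimension. For these fibrations $-K_X$ is nef, and one expects the problem to disappear once $p$ is large compared with $\dim X$.

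For curves this follows from Tate's theorem on genus change \cite{Tate}. Patakfalvi and Waldron \cite{PW} extended that theorem to all dimensions: on the normalisation $Y$ of $(X\otimes_K\ol K)_{\mathrm{red}}$, the pullback of $K_X$ is linearly equivalent to $K_Y+(p-1)C$ for an effective Weil divisor $C$. They deduced that regular del Pezzo surfaces are geometrically normal when $p\ge5$; see \cite{BT} for log del Pezzo surfaces. Ji and Waldron \cite{JW} showed that non-reducedness is measured by a movable part of $C$. They used this to prove that, on a Fano variety of dimension $n$ and Picard number one with $p>2n+1$, non-reducedness comes from the base of a rational fibration. They left open whether it can occur at all for large $p$. Recently Wang and Zhang \cite{WZ} proved that regular surfaces with $-K_X$ nef are geometrically integral when $p\geq7$, and asked whether they are geometrically normal for large $p$.

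We prove geometric normality in every dimension.

\subsection{Geometric normality}

A pair $(X,B)$ consists of a normal variety and an effective $\bQ$-divisor such that $K_X+B$ is $\bQ$-Cartier. We write $a(E;X,B)$ for the log discrepancy of a prime divisor $E$ over $X$, so that log canonical means $a\ge0$.

\begin{theorem}\label{main}
For every $n$ and $\eps>0$ there is $p_0(n,\eps)$ with the following property. Let $K$ be a field finitely generated over a perfect field of characteristic $p>p_0(n,\eps)$. Let $(X,B)$ be a projective pair of dimension $n$ over $K$, and assume that
\begin{itemize}
\item $H^0(X,\cO_X)=K$,
\item $-(K_X+B)$ is nef, and
\item $a(E;X,B)\in\{0\}\cup[\eps,\infty)$ for every prime divisor $E$ on or over $X$.
\end{itemize}
Then $X$ is geometrically integral and geometrically normal over $K$.
\end{theorem}

The last hypothesis holds for $\eps$-lc pairs, with no condition on the coefficients of $B$. It also holds, with $\eps=1/N$, for log canonical pairs such that $N(K_X+B)$ is Cartier. The bound does not depend on $[K:K^p]$ or on a polarisation.

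\begin{corollary}\label{cor:regular}
Let $X$ be a regular projective variety of dimension $n$ over an arbitrary field $K=H^0(X,\cO_X)$ of characteristic $p>p_0(n,1)$. If $-K_X$ is nef, then $X$ is geometrically integral and geometrically normal.
\end{corollary}

This answers both parts of \cite[Question 1.1]{WZ} in every dimension.

\subsection{Discrepancies after base change}

The pair $(X_{\ol K},B_{\ol K})$ need not be log canonical, however large $p$ is (Example \ref{ex:eta}). Our second result says that the failure is small. We extend log discrepancies homogeneously to all divisorial valuations.

\begin{theorem}\label{thm:disc}
Let $0<\eta<1$. In the situation of Theorem \ref{main}, suppose that $p$ is large in terms of $n$, $\eps$ and $\eta$.
\begin{enumerate}
\item Every divisorial valuation $v$ over $X_{\ol K}$ satisfies
\[a(v;X_{\ol K},B_{\ol K})\ge-\eta\,a(v;X,B).\]
\item Every prime divisor $E$ on or over $X$ with $a(E;X,B)\le1-\eta$ is geometrically reduced over $K$.
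\end{enumerate}
\end{theorem}

\subsection{Fano varieties and fibrations}

Theorem \ref{main} applies to $\eps$-lc Fano varieties of any Picard number. For these, the non-reduced base allowed in \cite{JW} does not occur in large characteristic. For fibrations we obtain the following.

\begin{corollary}\label{cor:fib}
Let $f\colon\mathcal X\to S$ be a projective morphism of normal varieties over an algebraically closed field of characteristic $p>p_0(n,\eps)$, of relative dimension $n$ and with $f_*\cO_{\mathcal X}=\cO_S$. Suppose that $(\mathcal X,\mathcal B)$ is a pair with all log discrepancies in $\{0\}\cup[\eps,\infty)$, and that $-(K_{\mathcal X}+\mathcal B)$ is $f$-nef. Then $f$ is separable and its general fibre is a normal variety.
\end{corollary}

With $\eps=1$ this covers terminal Mori fibre spaces and Iitaka fibrations of good minimal models, over bases of any dimension. Together with work of Ejiri and Patakfalvi it gives:

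\begin{corollary}\label{cor:alb}
Let $\mathcal X$ be a smooth projective variety with $-K_{\mathcal X}$ nef, over an algebraically closed field whose characteristic is large in terms of $\dim\mathcal X$. Then its Albanese morphism $f\colon\mathcal X\to A$ satisfies $f_*\cO_{\mathcal X}=\cO_A$ and has normal general fibre.
\end{corollary}

Our bound $p_0$ is not explicit, and we do not prove that it can be taken independent of $\eps$. Thus arbitrary klt Fano varieties are not covered. Theorem \ref{main} reduces that case to the existence of bounded complements in large characteristic.

\subsection{Structure of the paper}

The proof uses no resolution of singularities or minimal model program in characteristic $p$ beyond resolution of surfaces, and it does not assume boundedness. We work with subspaces of the function field which are stable under $p^{-e}$-linear maps. These maps are reviewed in Section \ref{sec:prelim}.

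In Section \ref{sec:witness} we define a \emph{witness}. This is a filtration which the maps lower by a bounded amount over $K$, but strictly raise after an inseparable base change. Any failure of Theorem \ref{main} or \ref{thm:disc} produces one. For non-reducedness this is shown in Section \ref{sec:insep}, using a pencil which corresponds to the movable part in \cite{JW}. In Section \ref{sec:adj} we show that a witness restricts to any geometrically reduced divisor of log discrepancy zero.

It remains to find such a divisor. In Section \ref{sec:fib} we construct a rational fibration whose generic fibre is geometrically integral and birationally bounded. In Section \ref{sec:small} we find on that fibre a geometrically reduced divisor of log discrepancy less than $\eps$, hence zero. Induction on dimension proves the theorems in Section \ref{sec:proofs}. Section \ref{sec:ex} contains examples.

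Several ideas are adapted from elsewhere. Section \ref{sec:fib} combines the differentiation method of \cite{EKL}, the successive minima of \cite{AI}, and the use of Frobenius to separate jets as in \cite{MS}. Comparing singularities on a bounded covering family is an idea of Birkar \cite{Bir19}, and Lemma \ref{lem:zero} is a version for sub-pairs of his bound on log canonical thresholds \cite{Bir21}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}

Unless stated otherwise, $K\subset F$ are fields finitely generated over a perfect field of characteristic $p$, and $q>1$ is a power of $p$. A valuation of $F/K$ is real-valued and trivial on $K$. It extends uniquely to any purely inseparable extension. A \emph{prime divisor} $E$ of $F/K$ is a prime divisor on a normal model, identified with $\ord_E$. Positive multiples of such valuations are \emph{divisorial}.

For a non-empty finite set $\fa\subset F^\times$ put $v(\fa)=\min_{f\in\fa}v(f)$. If $D$ is a Cartier divisor on a projective model, then $v(D)=v(\fa)-v(\fb)$ for suitable $\fa,\fb$ independent of $v$. We write $LU$ for the span of a set $U$ over a field $L$. For a multi-index, $\alpha<q$ means that $0\le\alpha_i<q$ for all $i$.

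\subsection{Operators}

An \emph{operator} on $F$ is a nonzero additive map $\phi\colon F\to F$ such that $\phi(g^qf)=g\phi(f)$ for some fixed $q$. A $p$-basis $y$ of $F$ gives an operator $\Tr$ for each $q$, characterised by
\begin{equation}\label{eq:expand}
f=\sum_{\alpha<q}y^\alpha\Tr(y^{q-1-\alpha}f)^q .
\end{equation}
Every operator has the form $\Tr(g\,\cdot)$ with $g\in F^\times$. For a valuation $v$, put
\[a_\phi(v)=\frac1{q-1}\sup_{\phi(f)\ne0}\bigl(v(f)-q\,v(\phi(f))\bigr)\in\bR\cup\{\infty\};\]
compare \cite{Canton}. Clearly $a_{\phi(g\cdot)}(v)=a_\phi(v)-v(g)/(q-1)$.

More generally, let $T$ be a nonzero additive map between valued fields with $T(g^Qf)=gT(f)$ for all $g$ in the target, where $Q=1$ is allowed. Put $N(T)=\sup(v(f)/Q-v(Tf))$. Then
\begin{equation}\label{eq:norm}
N(T_1T_2)=N(T_1)+N(T_2)/Q_1,
\end{equation}
because replacing $f$ by $g^{Q_2}f$ gives $T_2f$ any nonzero value without changing $v(f)/Q_2-v(T_2f)$. In particular $a_{\phi^e}=a_\phi$.

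On a normal model $X$, put $\Delta_\phi=\sum_D(1-a_\phi(D))D$. Then $(q-1)(K_X+\Delta_\phi)\sim0$, and $a_\phi(v)$ is the log discrepancy of the sub-pair $(X,\Delta_\phi)$ for divisorial $v$; see \cite{Schwede}. For $\phi=\Tr$, the divisor $-\Delta_\phi$ is that of the form $\bigwedge dy_i$.

Let $W$ be a regular projective model, and let $\cO$ be its local ring at the centre of $v$. For fixed $q$, the operators preserving $\cO$ are the maps $\phi(g\,\cdot)$ with $0\ne g\in\cO$, for a single $\phi$ which we call a \emph{generator}. Put $A_W(v)=a_\phi(v)$. If $f\in\cO\setminus\fm^{[q^e]}$, then $\phi^e(uf)=1$ for some $u\in\cO$, so $v(f)\le(q^e-1)A_W(v)$. Consequently, for $0\ne f\in\cO$ and for part $y_1,\dots,y_l$ of a regular system of parameters,
\begin{equation}\label{eq:izumi}
v(f)\le\mult(f)\,A_W(v),\qquad \textstyle\sum_i v(y_i)\le A_W(v).
\end{equation}

\subsection{Purely inseparable base change}

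Let $K'/K$ be finite and purely inseparable, and suppose that $F'=F\otimes_KK'$ is a field. Choose a nonzero $K$-linear map $\lambda\colon K'\to K$ and extend it to $F'\to F$. Every $F$-linear map $F'\to F$ is uniquely of the form $\lambda(u\,\cdot)$. So an operator $\phi$ on $F$ has a \emph{lift} $\phi'$ to $F'$, defined by
\[\lambda(g\,\phi'(f))=\phi(\lambda(g^qf))\qquad(f,g\in F').\]
Changing $\lambda$ conjugates $\phi'$ by an element of $K'$. For a divisorial valuation $v$ of $F/K$ put $\delta(v)=N(\lambda)$, which does not depend on $\lambda$.

\begin{lemma}\label{lem:lift}
\begin{enumerate}
\item If $U,V\subset F$ are $K$-subspaces and $\phi(U)\subset V$, then $\phi'(K'U)\subset K'V$.
\item If $\cO$ and $\cO\otimes_KK'$ are regular and $\phi$ is a generator, then so is $\phi'$.
\item $a_{\phi'}(v)=a_\phi(v)-\delta(v)$ for divisorial $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $K'V=\{f:\lambda(K'f)\subset V\}$. For (2), the map $\lambda$ generates $\Hom_\cO(\cO\otimes K',\cO)$, generators of dualising modules compose to generators, and $\lambda\phi'=\phi\lambda$. Applying \eqref{eq:norm} to this identity gives (3).
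\end{proof}

\begin{lemma}\label{lem:different}
Suppose that $F/K$ is separable and $K'=K^{1/p}$. Let $E$ be a prime divisor of $F/K$. If $K(E)/K$ is inseparable, then $\delta(E)\ge1-1/p$. If $\cO_E\otimes_KK'$ is not regular, then $\delta(E)\ge2-2/p$.
\end{lemma}

\begin{proof}
Adjoin the $p$th roots of a $p$-basis $t_1,t_2,\dots$ of $K$ one at a time, obtaining local rings $\cO_i$. Then $\delta(E)$ is the sum of the contributions $\delta_i$ of these steps. Taking for $\lambda$ the coefficient of $t_i^{(p-1)/p}$ shows that
\[\delta_i\ge(p-1)\ord_E(t_i^{1/p}-g)\ge0\qquad(g\in\cO_{i-1}).\]
The values of $\ord_E$ on $F'$ lie in $\frac1p\bZ$. So $\delta_i\ge1-1/p$ whenever $t_i$ is a $p$th power in the residue field of $\cO_{i-1}$. At any other step, regularity and the uniformiser are preserved.

In both cases of the lemma such an index exists. For the first one, write $t_i=g^p+h$ with $\ord_E h\ge1$. If $\ord_Eh\ge2$, then $\delta_i\ge2-2/p$. Otherwise $\cO_i$ is regular, and regularity can fail only after a second such index.
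\end{proof}

\subsection{Large characteristic}\label{sub:ultra}

We shall argue with sequences of counterexamples whose characteristics tend to infinity. We fix a non-principal ultrafilter and suppress the index. An assertion is understood to hold for almost all members, and a \emph{constant} is a number independent of the member. The phrases ``for large $q$'' and $O(1)$ refer to one member at a time.

Geometrically integral subvarieties $V\subset\bP^N_L$ with $N$ and $\deg V$ bounded have ideals generated in bounded degree \cite{Kleiman}. A sequence of them therefore defines a variety $V^*$ over the ultraproduct $L^*$ of the fields $L$, which has characteristic zero. A resolution of $V^*$, together with finitely many further smooth models, divisors and sections, is defined over a finitely generated subring of $L^*$. It therefore specialises to almost all members, preserving smoothness, normal crossings and multiplicities.

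\section{Witnesses}\label{sec:witness}

\subsection{Filtered series}

\begin{definition}
A \emph{filtered series} on $F/K$ is a family of $K$-subspaces $U^b_m\subset F$, indexed by a \emph{degree} $m\in\bZ$ and a real \emph{level} $b\ge0$. It is increasing in $m$, decreasing in $b$, zero for $m<0$, and satisfies:
\begin{enumerate}
\item[(S1)] $1\in U^0_0$ and $U^b_mU^{b'}_{m'}\subset U^{b+b'}_{m+m'}$;
\item[(S2)] every element of $F$ is a quotient of two elements of some $U^1_m$.
\end{enumerate}
It is \emph{linearly bounded} if there is $T$ with $U^b_m=0$ for $b>Tm$. An operator $\phi$ has \emph{type $(d,\gamma)$} on $U$ \emph{above $b_0$}, where $d\in\bZ_{\ge0}$ and $b_0\ge\max(\gamma,0)$, if
\[\phi\bigl(U^{qb-(q-1)\gamma}_{qm-d}\bigr)\subset U^b_m\qquad\text{for all $m$ and all }b\ge b_0 .\]
\end{definition}

Passing to an iterate of $\phi$ preserves $\gamma$, $b_0$ and $d/(q-1)$.

The \emph{closure} $\ol U{}^b_m$ is the set of $f\in F$ for which there are $h\ne0$ and $l$ with $hf^j\in U^{jb}_{l+jm}$ for all $j\ge0$. It is a filtered series, and is linearly bounded if $U$ is. Clearing denominators by (S2) shows two things: $\ol U{}^0_0$ contains the algebraic closure of $K$ in $F$, and $f^l\in\ol U{}^{lb}_{lm}$ implies $f\in\ol U{}^b_m$.

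\begin{lemma}\label{lem:closure}
If $\phi$ has type $(d,\gamma)$ on $U$ above $b_0$, then it does so on $\ol U$.
\end{lemma}

\begin{proof}
We adapt the usual argument with the conductor \cite[\S1.2]{BK}. Let $f\in\ol U{}^{b_1}_{m_1}$, where $m_1=qm-d$ and $b_1=qb-(q-1)\gamma$. Put
\[I^\beta_l=\{h: hf^j\in U^{\beta+jb_1}_{l+jm_1}\text{ for all }j\ge0\}\subset U^\beta_l.\]
Some $I^0_l$ is nonzero. The identity $h\phi(f)f^j=\phi(h^qf^{qj+1})$ gives $\phi(f)I^\beta_l\subset I^{\beta+b}_{l+m}$. Iterating this inclusion shows that $\phi(f)\in\ol U{}^b_m$.
\end{proof}

\subsection{Definition of a witness}

A \emph{discrepancy function} on $F/K$ is a function on divisorial valuations of the form $a(v)=a_{\phi_0}(v)+\sum_jc_jv(\fa_j)$, where the sum is finite and $c_j\in\bR$. It has \emph{gap $\eps$} if $a(E)\in\{0\}\cup[\eps,\infty)$ for all prime divisors $E$ of $F/K$.

Let $\Phi_1,\Phi_2,\dots$ be finite sets of operators, where the members of $\Phi_i$ share the same $q=q_i$. We say that they \emph{approximate} $a$ if there are finitely many sets $\fb_j$, independent of $i$, such that
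\[\max_{\phi\in\Phi_i}a_\phi(v)=a(v)+\sum_jc_{ij}v(\fb_j)\]
for all divisorial $v$, where $c_{ij}\to0$ as $i\to\infty$.

\begin{definition}
A \emph{witness of ratio} $C\ge1$ for $(F/K,a)$ consists of
\begin{itemize}
\item a finite purely inseparable extension $K'/K$ such that $F'=F\otimes_KK'$ is a field;
\item linearly bounded filtered series $U$ on $F/K$ and $U'$ on $F'/K'$ with $U\subset U'$, and a power $Q$ of $p$ such that $f^Q\in U^{Qb}_{Qm}$ for all $f\in U'^b_m$;
\item sets $\Phi_i$ approximating $a$, integers $d_i$ with $d_i/(q_i-1)\to0$, and a number $b_0$,
\end{itemize}
such that, above $b_0$, every $\phi\in\Phi_i$ has type $(d_i,-C)$ on $U$ and its lift $\phi'$ has type $(d_i,1)$ on $U'$.
\end{definition}

By rescaling levels, types $(d_i,-C)$ and $(d_i,\gamma)$ with $\gamma>0$ give a witness of ratio $C/\gamma$. The main technical result is the following. It is proved in Section \ref{sec:proofs}.

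\begin{theorem}\label{thm:nowitness}
Fix $n$, $C$ and $\eps$. Suppose that $F/K$ is separable of transcendence degree at most $n$, and that $a$ has gap $\eps$. If $p$ is large in terms of $n$, $C$ and $\eps$, then there is no witness of ratio $C$.
\end{theorem}

Two modifications of a witness preserve its ratio.
\begin{enumerate}
\item[(M1)] By Lemma \ref{lem:closure} we may replace $U$ and $U'$ by their closures. Then
\[U'^b_m=\{f\in F':f^Q\in U^{Qb}_{Qm}\},\]
and we may replace $K$ by its algebraic closure in $F$.
\item[(M2)] Given $0\ne g\in U^0_l$ with $l\ge1$, we may replace $U^b_m$ by $g^{-m}U^b_{lm}$, do the same for $U'$, and replace $\phi\in\Phi_i$ by $\phi(g^{-d_i}\,\cdot)$.
\end{enumerate}

\subsection{The operators of a pair}

Let $(X,B)$ be a projective pair over $K$ with $M=-(K_X+B)$ nef, and let $F=K(X)$. Choose $K_X=-\Delta_{\Tr}$ for some $p$-basis. Then
\[a(v):=a(v;X,B)=a_{\Tr}(v)+v(M)\]
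is a discrepancy function. Fix an effective very ample divisor $H\ge K_X$, and put $S_m=H^0(X,mH)\subset F$ for $m\ge0$ and $S_m=0$ for $m<0$. We regard $S$ as a filtered series which is constant in $b$. It is its own closure because $X$ is normal.

\begin{lemma}\label{lem:pair}
There are an integer $d$ and sets $\Phi_q$, approximating $a$ as $q\to\infty$, such that $\phi(S_{qm-d})\subset S_m$ for all $\phi\in\Phi_q$ and all $m$.
\end{lemma}

\begin{proof}
Let $NM$ be Cartier and put $j=N\lfloor(q-1)/N\rfloor$. By Fujita vanishing \cite{Fujita} and Castelnuovo--Mumford regularity, $D_q=jM+d_0H$ is globally generated for some $d_0$ independent of $q$. Let $\Phi_q$ consist of the operators $\Tr(g\,\cdot)$, where $g$ runs through a basis of $H^0(X,D_q)$. Then $\max_\phi a_\phi(v)=a_{\Tr}(v)+v(D_q)/(q-1)$, so these sets approximate $a$.

Put $d=d_0+N$. Since $B\ge0$, we have
\[(q-1)\Delta_\phi\ge-D_q-(q-1)K_X\ge-dH.\]
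So for $f\in S_{qm-d}$ and a prime divisor $D\subset X$, the definition of $a_\phi$ gives $\ord_D\phi(f)>-m\ord_DH-1$. Hence $\phi(f)\in S_m$.
\end{proof}

\section{Geometrically non-reduced varieties}\label{sec:insep}

\begin{proposition}\label{prop:insep}
In the situation of Lemma \ref{lem:pair}, suppose that $H^0(X,\cO_X)=K$, that $F/K$ is inseparable, and that $p\ge32\cdot48^n$, where $n=\dim X$. Then there is an intermediate field $K_1$ with $F/K_1$ separable and a witness of ratio $48^n$ for $(F/K_1,a)$.
\end{proposition}

\begin{proof}
We enlarge the ground field repeatedly. Suppose that $K$ is algebraically closed in $F$ and that $F/K$ is inseparable. Suppose also that we have a witness of ratio $C\le p/32$, not necessarily linearly bounded, with $K'\subset K^{1/p}$ and $Q=p$. We construct such a witness of ratio $48C$ over $K(c)$, for some $c\in F$ transcendental over $K$. At the start we take $K'=K$, $U=U'=S$ and $C=1$.

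\step{1}{The pencil.}
Write $K'=K(t^{1/p})$, where the family $t=(t_1,t_2,\dots)$ in $K$ is $p$-independent in $F$. By Lemma \ref{lem:lift}(1) we may enlarge $t$, replacing $U'$ by its span over the new $K'$, until $K\subset F^p(t)$. Then apply (M1).

Let $\partial_i=\partial/\partial t_i$ be the derivations of $F^p(t)$ over $F^p$. If they all preserved $K$, then $K=(K\cap F^p)(t)=K^p(t)$, and $F/K$ would be separable. So after renumbering there is $s\in K$ with $c=\partial_1s\notin K$. Put $z=c^{1/p}\in F'$.

Replacing $t_1$ by $s$ gives a second family $\tilde t$ with $F'=F(\tilde t^{1/p})$. Let $\lambda,\tilde\lambda\colon F'\to F$ be the coefficients of the top monomials in $t^{1/p}$ and $\tilde t^{1/p}$. Let $\phi'$ and $\tilde\phi$ be the corresponding lifts of $\phi\in\Phi_i$, and write $d=d_i$. The closure of $K(\tilde t^{1/p})U$ is $U'$. So $\tilde\phi$ has type $(d,-C)$ on $U'$, by Lemmas \ref{lem:lift} and \ref{lem:closure}.

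We claim that
\begin{equation}\label{eq:twolifts}
z^{p-1}\phi'(f)=\tilde\phi(z^{p-1}f).
\end{equation}
Complete $t$ to a $p$-basis $(t,y)$ of $F$. Then $(t^{1/p},y)$ and $(\tilde t^{1/p},y)$ are $p$-bases of $F'$, and the volume form of the second is $z$ times that of the first. The Cartier operator on top forms is independent of the $p$-basis, so for $q=p$ their operators satisfy $\widetilde{\Tr}=\Tr(z^{1-p}\,\cdot)$. These operators are the composites of $\tilde\lambda$ and $\lambda$ with one and the same nonzero map $F\to F'$, namely the $p$th root of the coefficient of $y^{p-1}$ over $F^p(t)$. Hence $\tilde\lambda=\lambda(z^{1-p}\,\cdot)$, which gives \eqref{eq:twolifts}.

\step{2}{The new series.}
For non-negative $b\in\bZ$ and $b\in\frac1p\bZ$ respectively, put
\begin{align*}
V^b_m&=\{f\in F: fc^i\in U_m^{2C(2b-i)}\text{ for all integers }0\le i\le b\},\\
V'^b_m&=\{f\in F': fz^i\in U'^{\,2C(2b-i/p)}_m\text{ for all integers }0\le i\le pb\}.
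\end{align*}
Extend to real $b$ by rounding up. These are filtered series. The description of $U'$ in (M1) shows that $V\subset V'$ and that $f^p\in V^{pb}_{pm}$ for $f\in V'^b_m$. We take $K(c)V$ and $K'(z)V'$ as the new series. The powers $c^l$ with $0\le l<q$ span $K(c)$ over $K\cdot K(c)^q$, and similarly for $z$. So it suffices to test the operators on elements $c^lf$ and $z^lf$.

Let $b\ge b_0$ be an integer, and let $f\in V^{qb+q-1}_{qm-d}$. For $i\le b$ we have $c^i\phi(c^lf)=\phi(c^{l+qi}f)$, and $c^{l+qi}f$ has level at least $2Cq(2b-i)+2C(q-1)$ in $U$. So $\phi(c^lf)\in V^b_m$. Allowing for rounding, $\phi$ has type $(d,-3)$ on $K(c)V$.

Now let $b\ge\max(2,b_0)$ and $b_1\ge qb-(q-1)/(8C)$ lie in $\frac1p\bZ$, and let $f\in V'^{b_1}_{qm-d}$. For $0\le i\le pb$ put $\beta=2C(2b-i/p)$.
\begin{itemize}
\item If $i\le pb-p+1$, then $z^i\phi'(z^lf)=\phi'(z^jf)$ with $j=l+qi\le pb_1$. The level of $z^jf$ in $U'$ is at least
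\[q\beta-2C(q-1)\Bigl(\frac1{4C}+\frac1p\Bigr)\ge q\beta-(q-1).\]
\item Otherwise $i\ge p-1$, and \eqref{eq:twolifts} gives $z^i\phi'(z^lf)=\tilde\phi(z^jf)$ with $j=l+qi-(q-1)(p-1)$. Here $0\le j\le qi-(q-1)(p-2)\le pb_1$. The level of $z^jf$ is at least
\[q\beta+2C(q-1)\Bigl(\frac{p-2}p-\frac1{4C}\Bigr)\ge q\beta+(q-1)C.\]
\end{itemize}
In both cases $z^i\phi'(z^lf)\in U'^\beta_m$, so $\phi'(z^lf)\in V'^b_m$. Rounding costs at most $q/p\le(q-1)/(16C)$. Thus $\phi'$ has type $(d,1/(16C))$ on $K'(z)V'$, and the new ratio is $48C$.

\step{3}{Conclusion.}
If $U$ is linearly bounded, then so is $V$. In the first round $V$ is linearly bounded too: if $f\neq0$ and $fc^b$ both lie in $S_m$, then $b$ times the degree of the polar divisor of $c$ is at most $m\deg H$. After each round, apply (M1) to make the ground field algebraically closed in $F$. The transcendence degree drops each time, so the extension becomes separable after at most $n$ rounds.
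\end{proof}

\section{Adjunction}\label{sec:adj}

The next result is a form of $F$-adjunction \cite{Schwede} along a valuation.

\begin{proposition}\label{prop:adj}
Suppose that $(F/K,a)$ has gap $\eps$ and a witness of ratio $C$. Let $E$ be a prime divisor of $F/K$ with $a(E)=0$ and $K(E)/K$ separable. Then $K(E)/K$ has a discrepancy function with gap $\eps$ and a witness of ratio $C$.
\end{proposition}

\begin{proof}
Fix a uniformiser $\pi$ of $\cO_E$. For a finite set $\fa$, let $\fa_E$ consist of the nonzero residues of the elements of $\pi^{-\ord_E\fa}\fa$. For an operator $\phi$, the number $k=(q-1)a_\phi(E)$ is an integer, and $\phi(\pi^k\,\cdot)$ has log discrepancy zero at $E$. So it preserves $\cO_E$ and $\fm_E$, and induces a nonzero operator $\phi_E$ on $K(E)$.

Let $w$ be a prime divisor of $K(E)/K$. By resolution in dimension two \cite{Lipman}, some model has a two-dimensional regular local ring with parameters $y_1,y_2$, such that $E=(y_1=0)$ and $w$ is the order in $y_2$ on $E$. Let $v_N$ be the monomial valuation with weights $(N,1)$, which is a prime divisor of $F/K$. For given $\fa$ and $\phi$, and for large $N$,
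\begin{equation}\label{eq:adj}
\begin{aligned}
v_N(\fa)&=\ord_E(\fa)\,v_N(\pi)+w(\fa_E),\\
a_\phi(v_N)&=a_\phi(E)\,v_N(\pi)+a_{\phi_E}(w).
\end{aligned}
\end{equation}
The first formula is clear. The second holds, with all terms zero, when $\Delta_\phi=(y_1y_2=0)$ locally. It then follows for every $\phi$ from the first.

If $a=a_{\phi_0}+\sum c_jv(\fa_j)$, put $a_E=a_{\phi_{0,E}}+\sum c_jw(\fa_{j,E})$. Since $a(E)=0$, we get $a_E(w)=a(v_N)$ for large $N$. So $a_E$ has gap $\eps$. Keep only those $\phi\in\Phi_i$ which maximise $a_\phi(E)$. By \eqref{eq:adj} the resulting sets of operators $\phi_E$ approximate $a_E$. Their exponents $k_i$ satisfy $k_i/(q_i-1)\to a(E)=0$.

By (S2) and (M2) we may assume that $U^1_1$ contains $1$, $\pi$, $\pi^{-1}$ and lifts of generators of $K(E)$. Then $\phi(\pi^{k_i}\,\cdot)$ and its lift have the types required of a witness, with $d_i+|k_i|$ in place of $d_i$. As $K(E)/K$ is separable, $\cO_E\otimes K'$ is a discrete valuation ring with uniformiser $\pi$ and residue field $K(E)\otimes K'$. By Lemma \ref{lem:lift}(1), the lift of $\phi(\pi^{k_i}\,\cdot)$ induces a map on this residue field, and this map is the lift of $\phi_E$. The images of $U^b_m\cap\cO_E$ and $U'^b_m\cap(\cO_E\otimes K')$ in the residue fields now form a witness.
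\end{proof}

\section{A bounded fibration}\label{sec:fib}

We use the conventions of \S\ref{sub:ultra}. Put
\[m_1=2n+6,\qquad m_2=nm_1+2,\qquad m_3=nm_1+m_2.\]

\begin{proposition}\label{prop:fib}
Fix $n\ge1$ and $C_1$. Consider a sequence of regular extensions $F/K$ of transcendence degree $n$. Suppose that each has increasing $K$-subspaces $R_m$, with $1\in R_0$ and $R_mR_l\subset R_{m+l}$, whose union has fraction field $F$. Assume that:
\begin{enumerate}
\item[(R1)] $R_{q_0}$ spans $F$ over $F^{q_0}$ for some $q_0$;
\item[(R2)] $R_m$ does not span $F$ over $F^q$ if $C_1m<q-1$;
\item[(R3)] some operator $\phi$ satisfies $\phi(R_{qm+1})\subset R_{m+1}$ for all $m\ge0$.
\end{enumerate}
Then there are constants $r\ge1$ and $\kappa$, and an intermediate field $L$ with $F/L$ regular of transcendence degree $r$, such that the following hold for all $m\geq1$.
\begin{enumerate}
\item $R_{m_1}$ contains a separating transcendence basis of $F/L$. Moreover $F=L(R_{m_2})$ and $\dim_LLR_m\le(\kappa m+1)^r$.
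\item Every $f\in LR_m$ has a power $f^u$ which is a quotient of two polynomials over $L$ of degree at most $2(n+1)um$ in elements of $R_{m_2}$.
\item For every constant $s>0$ and all large $q$, there is $\zeta\in F^\times$ with $L\zeta\subset L^qR_{\lfloor sq\rfloor}$.
\end{enumerate}
\end{proposition}

Let $\Omega$ be an algebraically closed field of infinite transcendence degree over $K$. Put $\mathfrak X=\Spec(\Omega\otimes_KF)$ and $\Omega R_m=\Omega\otimes_KR_m$. By a \emph{point} we mean an $\Omega$-point of $\mathfrak X$, that is, a $K$-embedding $\xi\colon F\to\Omega$. These are the points of a model of $F/K$ which are generic over $K$. They are dense in every closed subset of $\mathfrak X$, and $\mathrm{Aut}(\Omega/K)$ permutes them transitively.

The local ring $(\cO,\fm)$ at a point is regular of dimension $n$, and elements of $F^\times$ are units in it. Since $\cO/\fm^{[q]}=\Omega\otimes_{KF^q}F$, the space $R_m$ spans $F$ over $F^q$ exactly when $\Omega R_m$ surjects onto $\cO/\fm^{[q]}$.

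\begin{lemma}\label{lem:jets}
Let $g_1,\dots,g_k\in\Omega R_l\cap\fm$, and put $\mathcal Q=\cO/(g_1,\dots,g_k)$. Suppose that some elements $f_1,f_2,\dots$ of $\Omega R_m$ generate an $\fm$-primary ideal of $\mathcal Q$, and that their images in $\mathcal Q_{\mathrm{red}}$ lie in $\fm^j$. Then:
\begin{enumerate}
\item $\Omega R_{Nm/j+O(1)}$ surjects onto $\mathcal Q/\fm^N$ as $N\to\infty$;
\item $\Omega R_{m'}$ surjects onto $\mathcal Q/\fm^i$ whenever $m'>kl+(i+n)m/j+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (R1), $\Omega R_{q_0}$ contains a regular system of parameters. So some $\Omega R_{m_0}$ surjects onto $\mathcal Q/(f)$, and then $\Omega R_{m_0+um}$ surjects onto $\mathcal Q/(f)^u$. As $(f)^u\subset\fm^{ju-O(1)}\mathcal Q$, we get (1).

Let $I=(g_1,\dots,g_k)+\fm^i$. Apply (1) with $N=(i+n)q$ and multiply by the monomials $g^\alpha$ with $\alpha<q$. This shows that $\Omega R_{q(m'-1)}$ surjects onto $\cO/I^{[q]}$ for large $q$.

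Iterates of $\phi$ satisfy (R3), so we may assume that its $q$ is large. Take a $p$-basis $y$ of $K$ and a separating transcendence basis $x$ of $F/K$, and write $\phi=\Tr(h\,\cdot)$ for the $p$-basis $(y,x)$. Let $\Tr_x$ be the operator defined by $x$ over $\Omega$. For $f\in F$, \eqref{eq:expand} gives
\[\Tr_x(hf)=\sum_{\beta<q}y^{\beta/q}\otimes\phi(y^{q-1-\beta}f).\]
So $\Tr_x(h\,\cdot)$ maps $\Omega R_{q(m'-1)}$ into $\Omega R_{m'}$. It also maps $\cO$ onto $\cO$ and $I^{[q]}$ into $I$. This proves (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fib}]
\step{1}{Coordinates.}
By (R1), $\Omega R_{q_0}$ contains generators of $\fm^{q_0-1}$. So $\Omega R_{m_1}$ surjects onto $\cO/\fm^2$ by Lemma \ref{lem:jets}, and $R_{m_1}$ contains a separating transcendence basis $x$ of $F/K$. With $\phi$, $q$ and $h$ as in the last proof, \eqref{eq:expand} and (R3) give
\begin{equation}\label{eq:decomp}
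hR_q\subset\sum_{\alpha<q}x^\alpha\,K\{g^q:g\in R_{m_2}\}.
\end{equation}
Since $q$ can be arbitrarily large, $F=K(R_{m_2})$. Taking $u=\lfloor q/m\rfloor$ proves (2) for any intermediate field $L$. It also follows from \eqref{eq:decomp} that the Hasse derivatives in $x$ of order less than $q$ map $h\,\Omega R_q$ into $\Omega R_{m_3q}$.

\step{2}{Short subvarieties.}
Let $Z_\xi(m,j)\subset\mathfrak X$ be the zero scheme of $\Omega R_m\cap\fm_\xi^j$. For constants $m,j\ge1$, let $r(m,j)$ be its dimension at $\xi$. This does not depend on $\xi$, and is non-increasing in $m$. If $j>nC_1m$ it is positive; otherwise Lemma \ref{lem:jets}(1) with $N=nq$ would contradict (R2). Put
\[r=\min_m\max_jr(m,j)\ge1 .\]
Fix $m\ge m_1$ attaining the minimum, and put $m'=nm+n+3$. Choose $j_0$ with $r(m',j_0)=r$, and put $\kappa=j_0^n+1$.

Call an $r$-dimensional subvariety $\Lambda\subset\mathfrak X$ \emph{short at $\xi$} if $\xi$ is a regular point of $\Lambda$ and
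\[\ord_\xi(f|_\Lambda)\le\kappa l\qquad\text{for all $l\ge1$ and $f\in\Omega R_l$ with $f|_\Lambda\ne0$.}\]
Let $\Lambda$ be an $r$-dimensional component of $Z_\xi(m',j_0)$ through $\xi$. We show that it is short at its general points.

The restriction of $\Omega R_{m'}$ to $\Lambda$ has dimension less than $\kappa$. Also $\Lambda$ is a component of $Z_\xi(m,j_0)$, and so of the zero set of $n-r$ elements of $\Omega R_m$. Let $\xi'$ be a regular point of $\Lambda$ which lies on no other component of this zero set. Suppose that $f\in\Omega R_l$ violates shortness at $\xi'$. Cutting further by $r-1$ general linear combinations of the $x_i-x_i(\xi')$ gives a scheme whose reduction is a regular curve at $\xi'$, on which $f\ne0$. By Lemma \ref{lem:jets}(2) with $i=\kappa$, the restriction of $\Omega R_{m'}$ to this curve has dimension at least $\kappa$. This is a contradiction.

\step{3}{Multiplicities propagate.}
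Put $\kappa'=\kappa m_3+1$. Suppose that $\Lambda$ is short at $\xi$, and that $f\in\Omega R_m\cap\fm_\xi^j$ with $j\ge2\kappa'm$. We claim that $f$ has order at least $j/\kappa'$ at every point of $\Lambda$.

Let $u=\lceil\kappa'q/j\rceil$, so that $f^u\in\Omega R_q$ for large $q$. The Hasse derivatives of $hf^u$ of order less than $q$ lie in $\Omega R_{m_3q}$ and have order greater than $\kappa m_3q$ at $\xi$. So they vanish on $\Lambda$. Hence $f^u$ has order at least $q$ along $\Lambda$, and the claim follows as $q\to\infty$.

\step{4}{At each point there is a unique short subvariety.}
Let $\Lambda$ be as in Step 2, short at $\xi_1$. Let $\xi_2\in\Lambda$ be generic over a finitely generated extension $k_0$ of $K$ over which $\Lambda$, $\xi_1$ and the equations of Step 2 are defined. Then $\Lambda$ is short at $\xi_2$.

Let $\Lambda'$ be any subvariety which is short at $\xi_2$, and put $j=\kappa'(\kappa m+1)$. By Step 3, elements of $\Omega R_m\cap\fm_{\xi_1}^j$ have order greater than $\kappa m$ at $\xi_2$. So $\Lambda'$ lies in a component of $Z_{\xi_1}(m,j)$. This component is defined over $\ol{k_0}$ and contains $\xi_2$, so it contains $\Lambda$ and $\xi_1$. Its dimension is therefore at most $r$, and $\Lambda'=\Lambda$. By transitivity, there is a unique short subvariety $\Lambda_\xi$ at every point $\xi$.

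\step{5}{$\Lambda_\xi$ is defined over $\xi(F)$.}
Put $j=\kappa m'+1$. Then $\Lambda_\xi$ is a component of $Z=Z_\xi(m',j)$, and $Z$ is defined over $\xi(F)$. We bound the multiplicity of this component.

Put $i=j^n+1$. Let $\mathcal Q$ be the quotient of $\cO$ by $r$ general linear combinations of the $x_k-x_k(\xi)$. The elements of $\Omega R_m\cap\fm^{im}$ generate a primary ideal of $\mathcal Q$, so $\Omega R_{m'}$ surjects onto $\mathcal Q/\fm^i$ by Lemma \ref{lem:jets}(2). Hence $\mathcal Q/(I_Z+\fm^i)$ has length at most $j^n<i$. By Nakayama's lemma, $\mathcal Q/I_Z$ has length at most $j^n$. The multiplicity of a parameter ideal is at most its colength, so $Z$ has multiplicity at most $j^n$ along $\Lambda_\xi$.

Now $j^n<p$, while a variety which is not geometrically reduced has geometric multiplicity divisible by $p$. So $\Lambda_\xi$ is defined over the separable closure of $\xi(F)$. By uniqueness it is Galois invariant, and hence is defined over $\xi(F)$.

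Take $\xi=\xi_2$, so that $\Lambda=\Lambda_\xi$, and identify $F$ with $\xi(F)$. Let $L\subset F$ be the smallest field of definition of $\Lambda$ containing $K$. As $\xi$ is generic on $\Lambda$ over $L$, the extension $F/L$ is regular and $\Lambda=\Spec(\Omega\otimes_LF)$. Shortness bounds $\dim_LLR_l$ by $(\kappa l+1)^r$. This proves (1).

\step{6}{Proof of (3).}
If $r=n$, then $L=K$ and we take $\zeta=1$. Otherwise let $z_1,\dots,z_{n-r}$ be a separating transcendence basis of $L/K$. Let $(\cO_I,I)$ be the localisation of $L\otimes_KF$ at the kernel of multiplication. It is regular, with parameters $z_i\otimes1-1\otimes z_i$. Clearing denominators gives parameters $y_i$ in some $L\otimes R_l$.

Fix a large constant $\mu$. By Step 3, the elements of $\Omega R_m$ of order at least $\mu$ along $\Lambda$ have $\Lambda$ as a component of their zero set. This subspace is defined over $L$. So there are $f_1,f_2,\dots\in(L\otimes R_m)\cap I^\mu$ generating an $I$-primary ideal.

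Choose a monomial $f^\alpha\notin I^{[q]}$ of maximal degree, and then a monomial $y^\beta$ of maximal degree with $f^\alpha y^\beta\notin I^{[q]}$. Then $|\alpha|\le nq/\mu$, and $|\beta|=O(1)$ because $y^\beta\notin(f)$. If $\mu>nm/s$, we have found an element of $L\otimes R_{\lfloor sq\rfloor}$ generating the socle of
\[\cO_I/I^{[q]}=L\otimes_{KL^q}F=\bigoplus_{\alpha<q}z^\alpha\otimes F.\]
Its class is $\sum_{\alpha<q}z^\alpha\otimes z^{q-1-\alpha}\zeta$ for some $\zeta\in F^\times$. Comparing components gives $z^\alpha\zeta\in L^qR_{\lfloor sq\rfloor}$ for all $\alpha<q$, which is (3).
\end{proof}

\section{Divisors of small log discrepancy}\label{sec:small}

\subsection{A lemma in characteristic zero}

The sub-pairs that we meet need not have effective boundary, so the bound of \cite{Bir21} does not apply to them. We prove what we need directly.

\begin{lemma}\label{lem:zero}
Let $W$ be a smooth projective variety over a field $L$ of characteristic zero, with an effective very ample divisor $H$. For every integer $d\ge1$ and $0<\eps\le1$ there are $0<c<1$ and $M$ with the following property. Let $\Gamma(v)=(v(\fa)-v(\fb))/m$, where $m\ge1$ and $\fa,\fb\subset H^0(W,dmH)$. If $\Gamma(v)\ge(1-c)A_W(v)$ for some divisorial $v$, then there is a prime divisor $E$ over $W$ with
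\[A_W(E)\le M\qquad\text{and}\qquad A_W(E)-\Gamma(E)<\eps.\]
\end{lemma}

\begin{proof}
All valuations in this proof are Abhyankar, equivalently quasi-monomial \cite{JM}, and the trivial valuation is allowed. On a finite extension of $L(x)=L(x_1,\dots,x_r)$, let $A_x(v)$ be the log discrepancy of the form $dx=dx_1\wedge\dots\wedge dx_r$. In characteristic zero this is the value of $v$ on $dx/\bigwedge(dy_i/y_i)$, for any $y_1,\dots,y_r$ with algebraically independent initial forms. In particular it is unchanged by finite extensions.

\step{1}{Averaging over conjugates.}
Let $\mathcal P_d$ be the set of functions $\min_i(v(f_i)/m+c_i)$, where $m$ is a positive integer, $c_i\in\bR$, and the $f_i\in L[x]$ are finitely many nonzero polynomials of degree at most $dm$. Let $\mathcal D_d$ be the set of differences of two such functions.

Say that an element integral over $L[x]$ has degree at most $e$ if every extension of the valuation $-\deg$ is at least $-e$ on it. We may allow such elements as the $f_i$, provided that the family $(f_i,c_i)$ is Galois stable. Indeed, by the theory of Newton polygons, the least value of $v$ on a set of conjugates is $\min_lv(e_l)/l$, where the $e_l$ are their elementary symmetric functions.

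Suppose that $P_j-Q_j$, for $1\le j\le k$, are built in this way from integral elements, and that the Galois group permutes the pairs $(P_j,Q_j)$. The sum of the $l$ largest of the values $P_j-Q_j$ is
\[\sum_jP_j-\min_{|J|=l}\Bigl(\sum_{j\notin J}P_j+\sum_{j\in J}Q_j\Bigr).\]
So the mean of the $l$ largest values lies in $\mathcal D_{dk/l}$.

\step{2}{Rounding.}
We prove by induction on $r$ that there are $c_0>0$ and $e$, depending only on $r$ and $d$, with the following property.

\emph{Let $\psi\in\mathcal D_d$, and suppose that $A_x-\psi$ has minimum zero. Then there is $\rho\in\bR^r$ such that, whenever $b$ is a positive integer and some $\rho'\in\frac1b\bZ^r$ satisfies $|\rho-\rho'|_\infty\le\eta$ with $\eta>0$, there is a valuation $w$ with values in $\frac1{eb}\bZ$ and $A_x(w)-\psi(w)\le c_0\eta$.}

The case $r=0$ is trivial. Write $\psi=P-Q$ with $P=\min_i(v(f_i)/m+c_i)$. After a general linear change of coordinates, the degree of each $f_i$ in $x_r$ is its total degree. Its roots in $x_r$ are then integral of degree at most one.

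Let $u$ be a valuation of $L(x_1,\dots,x_{r-1})$, extended to the algebraic closure. Its Abhyankar extensions to $L(x)$ are the valuations $(u;\alpha,t)$ attached to the discs $\{\beta:u(\beta-\alpha)\ge t\}$, namely
\[\textstyle\sum_la_l(x_r-\alpha)^l\mapsto\min_l(u(a_l)+lt).\]
We have $A_x(u;\alpha,t)=A_x(u)+t$. The left derivative in $t$ of the value of a polynomial is its number of roots in the disc. So $P$ and $Q$ have slopes in $[0,d]$.

Let $A_x-\psi$ vanish at $(u_0;\alpha_0,\rho_r)$. The left derivative of $\psi$ there is at least $1$. So some $f_i$ has at least $m$ roots in this disc, out of at most $dm$. Let $\psi_1(u)$ be the mean of the $m$ largest of the numbers $\psi(u;\alpha,\rho_r)-\rho_r$, where $\alpha$ runs through the roots of this $f_i$ with multiplicity. By Step 1, $\psi_1\in\mathcal D_{d^2}$. Moreover $A_x-\psi_1$ is non-negative and vanishes at $u_0$.

Induction gives $\rho_1,\dots,\rho_{r-1}$ and constants $c_0'$ and $e'$. Given $\rho'$, it also gives $u$ with values in $\frac1{e'b}\bZ$ and a root $\alpha$ such that
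\[(A_x-\psi)(u;\alpha,\rho_r)\le s:=c_0'\eta.\]
Since $A_x-\psi\ge0$ at $(u;\alpha,\rho_r-2s)$, the slope of $\psi$ is at least $1/2$ somewhere between these two radii. So the disc with centre $\alpha$ and parameter $\rho_r-2s$ contains at least $m/2$ roots of some $f_j$. Hence it has at most $2d$ conjugates over the henselisation at $u$. The mean $\beta$ of the roots of $f_j$ in the disc lies in the disc, and has degree at most $2d$ over the henselisation.

The valuation $w=(u;\beta,\rho_r')$ has values in $\frac1{eb}\bZ$, where $e=(2d)!\,e'$. Moving from $(u;\alpha,\rho_r)$ to $w$ through the larger disc gives $(A_x-\psi)(w)\le s+(d+1)(4s+\eta)$. This completes the induction.

\step{3}{Conclusion.}
Choose a finite morphism $W\to\bP^r$ for which $H$ is the pullback of the hyperplane at infinity. Let $\Theta$ be the divisor of $dx$ on $W$, so that $A_x(v)=A_W(v)+v(\Theta)$. Assume that $c\le1/2$. A log resolution gives a rational number $0<t\le1/(1-c)$ such that $A_W\ge t\Gamma$, with $A_W=t\Gamma=1$ at some divisorial valuation. Put
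\[\psi^\sharp(v)=\min(1,2t\Gamma(v)-1)+v(\Theta),\]
so that
\[A_x-\psi^\sharp=(A_W-t\Gamma)+|t\Gamma-1|.\]
For a valuation of $L(x)$, let $\psi$ be the maximum of $\psi^\sharp$ over its extensions to $L(W)$. By Step 1, $\psi\in\mathcal D_{d'}$ for some $d'$ depending only on $W$, $H$ and $d$. So Step 2 applies.

For any $N$, Dirichlet's theorem gives $b\le N^r$ and $\rho'\in\frac1b\bZ^r$ with $|\rho-\rho'|_\infty\le1/(bN)$. After multiplying $e$ by $[L(W):L(x)]!$, we obtain a valuation $w$ of $L(W)$ with values in $\frac1{eb}\bZ$ and
\[(A_W(w)-t\Gamma(w))+|t\Gamma(w)-1|\le\frac{c_0}{bN}.\]
Take $N>2c_0e/\eps$. Then $\Gamma(w)>0$ and $A_W(w)\le2$. Being non-trivial, discrete and Abhyankar, $w$ is divisorial, and $\ord_E=lw$ for a prime divisor $E$ and some $l\le eb$. So $A_W(E)\le M:=2eN^r$ and $A_W(E)-t\Gamma(E)<\eps/2$. Finally $A_W(E)-\Gamma(E)<\eps/2+cM$, and we take $c=\eps/(2M)$.
\end{proof}

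\subsection{From a witness to a divisor}

\begin{proposition}\label{prop:small}
Fix $n$, $C$ and $0<\eps\le1$. Suppose that $F/K$ is separable of transcendence degree $n$, and that $(F/K,a)$ has a witness of ratio $C$. Then $n\ge1$. If $p$ is large in terms of $n$, $C$ and $\eps$, there is a prime divisor $E$ of $F/K$ with $K(E)/K$ separable and $a(E)<\eps$.
\end{proposition}

\begin{proof}
By (M1) we may assume that $F/K$ is regular.

\step{1}{Normalising the witness.}
Let $T=\sup\{b/m:m\geq1,\ U^b_m\ne0\}$. This is positive and finite, and it is the same for $U'$. Call $mT-b$ the \emph{depth} of $U^b_m$. Depths add under multiplication, and in degree $m$ there are nonzero spaces of depth $o(m)$. Put
\[\tau=\inf\Bigl\{\frac{mT-b}{q-1}:U^b_m\text{ spans $F$ over }F^q\Bigr\},\]
which is finite by (S2).

Suppose that a space of depth $y(q_0-1)$ spans $F$ over $F^{q_0}$. The products $f_0f_1^{q_0}\cdots f_{e-1}^{q_0^{e-1}}$ of its elements span $F$ over $F^q$, where $q=q_0^e$. Fix a large $l$ and a small $\eta>0$. Take an iterate $\phi$ of an operator of the witness, with $d/(q-1)\le\eta$ and $q$ a large power of $q_0$. After multiplying by an element of depth $o(q)$, we find a space of degree $ql-d$ and depth $yq+o(q)$ which spans $F$ over $F^q$. So $\phi$ does not vanish on it, and $\phi'$ does not vanish on its $K'$-span. Their images are nonzero in degree $l$, with depths at most
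\[y+C+\eta T+o(1)\qquad\text{and}\qquad y-1+\eta T+o(1).\]
The second bound gives $y\ge1$, so $\tau\ge1$. In particular $n\ge1$, since $\tau=0$ when $F=K$.

Now take $y<2\tau$. The first bound gives a nonzero $g$ of degree $l$ and depth at most $(C+2)\tau$, for any large $l$. Apply (M2) to $g$. This preserves depths and multiplies $T$ by $l$. We keep the old value of $\tau$, and write $T$ for the new supremum. Put $D=(2C+3)\tau$, choose $l$ so that $T-D\ge b_0$, and define filtered series
\[R^b_m=U_m^{m(T-D)+b},\qquad R'^b_m=U'^{\,m(T-D)+b}_m .\]
Write $R_m=R^0_m$. The depth of $R^b_m$ is $Dm-b$, and $1\in R_1^{(C+1)\tau}$.

Let $\phi$ be an operator of the witness, or an iterate of one, with $d\max(T,1)\le q-1$. Then, above $0$,
\begin{equation}\label{eq:types}
\phi\text{ has type }(q-1,0)\text{ on }R,\qquad\phi'\text{ has type }(d+1,0)\text{ on }R'.
\end{equation}
The second statement follows from $dT\le q-1$. For the first, take $f\in R^{qb}_{qm-q+1}$ and multiply it by $1$ to raise its degree to $qm-d$. This adds at most $(q-1)(C+2)\tau$ to its depth. Its level in $U$ is then at least
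\[q\bigl(m(T-D)+b\bigr)+(q-1)(C+1)\tau-dT\ \ge\ q\bigl(m(T-D)+b\bigr)+(q-1)C,\]
as required.

So $R$ satisfies (R3). It satisfies (R1) because $D>y$, and (R2) with $C_1=2C+3$ by the definition of $\tau$.

\step{2}{The bounded fibre.}
Suppose that the proposition fails. Take a sequence of counterexamples as in \S\ref{sub:ultra} and apply Proposition \ref{prop:fib}. By part (1), $LR_{m_2}$ defines a projective model of $F/L$ of bounded degree and embedding dimension. Resolving its ultraproduct gives $W^*$, and hence smooth projective models $W$ of $F/L$.

Let $x_1,\dots,x_r\in R_{m_1}$ be a separating transcendence basis of $F/L$, and let $\Theta$ be the divisor of $dx$ on $W$. Let $H$ be an effective very ample divisor, coming from $W^*$, whose support contains $\Theta$ and the poles of $R_{m_2}$. The variety $W'=W\otimes_KK'$ is smooth over $L\otimes_KK'$ and has function field $F'$. Write $A=A_W$ and $A'=A_{W'}$.

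By Proposition \ref{prop:fib}(2), the divisors of zeros and poles of $0\ne f\in LR_m$ have degree at most a constant times $m$. So \eqref{eq:izumi} gives a constant $c_1$ such that, for every valuation $v$ of $F/L$ and $m\geq1$,
\begin{equation}\label{eq:bound}
|v(f)|\le c_1mA(v),\qquad|v(\Theta)|\le c_1A(v),
\end{equation}
and the same holds with $A'$ in place of $A$.

Let $s<1/(8C+12)$ be a small positive constant and $N$ a large constant, both to be chosen in Step 5. The constants $c_1,c_2,\dots$ will not depend on them. Take one set $\Phi$ of the witness with $d\le s(q-1)$ and $dT\le q-1$. Iterate its members so that $q$ is large. Take $\zeta$ from Proposition \ref{prop:fib}(3), and let
\[\Psi=\{\phi(\zeta\,\cdot):\phi\in\Phi\}.\]
By \eqref{eq:types} and the choice of $\zeta$, each $\psi\in\Psi$ has type $(2(q-1),0)$ on $LR$. Its lift $\psi'$ has type $(d',0)$ on $LR'$, where $d'=d+1+\lfloor sq\rfloor\le3s(q-1)$. The same holds on the closures.

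Let $\Tr$ be defined by $x$ together with a $p$-basis $y$ of $L$, and write $\psi=\Tr(g_\psi\,\cdot)$. As in \eqref{eq:decomp}, $g_\psi$ is a polynomial over $L$ in elements of $R_{m_2}$, and it lies in $LR_{m_3q}$. Put
\[\Gamma(v)=\frac1{q-1}\min_\psi v(g_\psi)-v(\Theta).\]
Using Lemma \ref{lem:lift}(2), we have
\[\max_\psi a_\psi=A-\Gamma,\qquad\max_\psi a_{\psi'}=A'-\Gamma.\]

\step{3}{An element of large depth.}
Fix $\psi_1\in\Psi$ and write $g=g_{\psi_1}$. Take a power $q'$ of $p$ much larger than $q$, and put $m=(nm_1+1)q'$. The elements $gx^\alpha$ with $\alpha<q'$ lie in $LR_{m-1}$. We claim that one of them does not lie in $\ol{LR}{}^{\,Dm-\tau q'/2}_m$.

Suppose that they all do. For $q''=q'^e$, consider the products $\prod_{j<e}(gx^{\alpha_j})^{q'^j}$. They span $F$ over $LF^{q''}$. After multiplication by one fixed element, they lie in a space $LR^b_l$ with
\[Dl-b\le\frac\tau2\cdot\frac{q'}{q'-1}\,q''+O(1).\]
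By Proposition \ref{prop:fib}(3) applied to $q''$, the space $R^b_lR_{\lfloor sq''\rfloor}$ spans $F$ over $F^{q''}$. Since $sD<\tau/4$, its depth is less than $\tau(q''-1)$ for large $e$. This contradicts the definition of $\tau$.

Let $f_0=gx^\alpha$ be as in the claim. Write $\tau q'/2=\theta Dm$, where $\theta>0$ depends only on $n$ and $C$.

\step{4}{A maximum principle.}
We construct a valuation $w$ of $F'/L$ and $\sigma\ge0$ such that
\begin{equation}\label{eq:w}
A(w)-\Gamma(w)\le2\sigma,\qquad A'(w)-\Gamma(w)\le3s\sigma,\qquad\sigma\le c_2A'(w),
\end{equation}
and $A'(w)>0$. We follow Berkovich's construction of multiplicative seminorms \cite[Chapter 1]{Berkovich}, keeping track of the operators.

Form the graded rings
\[\mathcal A=\bigoplus_j\ol{LR}{}^0_j\,\chi^j\ \subset\ \mathcal A'=\bigoplus_j\ol{LR'}{}^0_j\,\chi^j.\]
For homogeneous $u$, let $\nu(u)$ be the supremum of its levels. This is the same in both rings, since $Q$th powers carry $\mathcal A'$ to $\mathcal A$. It satisfies the ultrametric inequality in each degree, and
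\[\nu(uu')\ge\nu(u)+\nu(u'),\qquad\nu(u^l)=l\nu(u),\qquad\nu(1)=0.\]
An operator $\psi$ of type $(k,0)$ acts by $f\chi^{qj-k}\mapsto\psi(f)\chi^j$, and by zero in the other degrees. Then $\nu(\psi u)\ge\nu(u)/q$ on $\mathcal A$ and $\nu(\psi'u)\ge\nu(u)/q$ on $\mathcal A'$, for all $\psi\in\Psi$. Call a function with values in $\bR\cup\{\infty\}$ \emph{admissible} if it has all of these properties.

If $\nu$ is admissible and $\nu(h)<\infty$, then
\[\nu_h(u)=\lim_{l\to\infty}\bigl(\nu(uh^l)-l\nu(h)\bigr)\ge\nu(u)\]
is admissible too. For the operator inequalities, use $\psi(u)h^l=\psi(uh^{ql})$ with $l$ divisible by $Q$. Take $P=f_0\chi^m$. Then $\nu_P$ extends to an admissible function on $\mathcal A'[1/P]$, with $\nu_P(P^{\pm1})=\pm\nu(P)$. By Zorn's lemma there is a maximal admissible $\tilde\nu\ge\nu_P$ on this ring. Maximality gives $\tilde\nu_h=\tilde\nu$ whenever $\tilde\nu(h)<\infty$. So $\tilde\nu$ is additive on products, and $\tilde\nu(P)=\nu(P)$.

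Since $\chi$ divides $P$, the number $\sigma=\tilde\nu(\chi)\ge0$ is finite. Put $w(f)=\tilde\nu(f\chi^j)-j\sigma$ for $f\chi^j\in\mathcal A'$. This is trivial on $L$, and $w(g)<\infty$ because $g\chi^{m_3q}$ divides $P$.

Suppose that the prime ideal $\{w=\infty\}$ is nonzero. As $F'$ is algebraic over $L(x)$, it contains a nonzero $u\in L[x]$. The identity
\[g\Tr(y^\beta x^\alpha u)=\psi_1(g^{q-1}y^\beta x^\alpha u)\]
shows that it contains the coefficients of $u$ in \eqref{eq:expand}. These are polynomials of degree at most $(\deg u)/q$. Repeating, we find a nonzero element of $L$ in the ideal, which is absurd. So $w$ extends to a valuation of $F'$.

The operator inequalities extend to the fraction fields by clearing denominators with $q$th powers. They say that $a_\psi(w)\le2\sigma$ and $a_{\psi'}(w)\le3s\sigma$. These are the first two inequalities of \eqref{eq:w}; in particular $A(w)$ and $A'(w)$ are finite.

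By Step 3, $w(f_0)+m\sigma\le(1-\theta)Dm$. On the other hand $w(f)+j\sigma\ge b$ for $0\ne f\in R^b_j$, and $b/j$ can be arbitrarily close to $D$. With \eqref{eq:bound} this gives
\[D-c_1A'(w)\le\sigma\le(1-\theta)D+c_1A'(w).\]
Hence $0<\theta D\le2c_1A'(w)$, and \eqref{eq:w} holds with $c_2=(1+2/\theta)c_1$.

\step{5}{Passing to characteristic zero.}
The functions $g_\psi$ have unbounded degree, so we replace them by Frobenius roots as in \cite{BMS}. Let $\fa$ consist of the nonzero elements $\Tr(y^\beta x^\alpha g_\psi^N)$, for $\psi\in\Psi$ and $\alpha,\beta<q$. Formula \eqref{eq:expand} bounds $v(\fa)$ from above, and the equality $a_{\Tr}(v)=A(v)+v(\Theta)$ bounds it from below. Together they give
\begin{equation}\label{eq:roots}
\Bigl|v(\fa)-\frac Nq\min_\psi v(g_\psi)\Bigr|\le\sum_i|v(x_i)|+|v(\Theta)|+\Bigl(1-\frac1q\Bigr)A(v).
\end{equation}
Put $\Gamma_N(v)=v(\fa)/N-v(\Theta)$. For $q>N$, \eqref{eq:bound} and \eqref{eq:roots} give
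\[|\Gamma_N-\Gamma|\le\frac{c_3}NA.\]

Apply \eqref{eq:roots} to prime divisors on $W$. Outside $H$ the right-hand side is less than $1$ and the $g_\psi$ are regular, so $\fa$ has no poles there. Along $H$ its pole orders are at most a constant times $N$. So $\fa\subset H^0(W,c_4NH)$. Replace $\fa$ by a basis of its $L$-span. Then $\Gamma_N$ defines a function on $W^*$ of the kind considered in Lemma \ref{lem:zero}, with a degree bound independent of $s$ and $N$. Let $c$ and $M$ be given by that lemma for $\eps/2$.

By \eqref{eq:bound} and \eqref{eq:w} we have $A(w)\le c_5A'(w)$, and so
\[\Gamma_N(w)\ge\Bigl(1-3sc_2-\frac{c_3c_5}N\Bigr)A'(w).\]
Now choose $s$ and $N$ so that
\[3sc_2+\frac{c_3c_5}N\le c\qquad\text{and}\qquad M\Bigl(2c_1s+\frac{c_3}N\Bigr)\le\frac\eps4.\]
For each member of the sequence, choose $\Phi$ so that $|a-\max_{\phi\in\Phi}a_\phi|\le\eps/4$ on all divisorial valuations of $F/L$ with $A\le M$. This is possible by \eqref{eq:izumi} and the definition of approximation.

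Take a log resolution of $\fa$ and $\Theta$ on $W^*$, and specialise it. Let $E_j$ be the components of the resulting simple normal crossings divisor, which includes the exceptional divisors. Its strata are smooth over $L$, so it still has simple normal crossings after base change to $K'$. By \eqref{eq:izumi},
\[\sum_j\Gamma_N(E_j)\,w(E_j)=\Gamma_N(w)\ge(1-c)A'(w)\ge(1-c)\sum_jA(E_j)\,w(E_j).\]
The left-hand side is positive. Hence $\Gamma_N(E_j)\ge(1-c)A(E_j)$ for some $j$, and this also holds on $W^*$.

Lemma \ref{lem:zero} now gives a prime divisor on a smooth model over $W^*$. Specialise it and take a component. We obtain a prime divisor $E$ of $F/L$ which is generically smooth over $L$, with $A(E)\le M$ and $A(E)-\Gamma_N(E)<\eps/2$. As $L/K$ is separable, so is $K(E)/K$. Finally $\zeta\in LR_{\lfloor sq\rfloor}$, so \eqref{eq:bound} gives
\[a(E)\le A(E)-\Gamma(E)+\frac{\ord_E\zeta}{q-1}+\frac\eps4<\frac\eps2+M\Bigl(\frac{c_3}N+2c_1s\Bigr)+\frac\eps4\le\eps.\]
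This contradicts the choice of the sequence.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:nowitness}]
We may assume that $\eps\le1$. Take a counterexample of least transcendence degree. Proposition \ref{prop:small} gives a prime divisor $E$ with $K(E)/K$ separable and $a(E)<\eps$. The gap forces $a(E)=0$. Then Proposition \ref{prop:adj} gives a counterexample of smaller transcendence degree.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{thm:disc}]
Let $F=K(X)$ and $a=a(\,\cdot\,;X,B)$. For any intermediate field $K_1$, the prime divisors of $F/K_1$ are prime divisors of $F/K$, so $a$ has gap $\eps$ on $F/K_1$. By Proposition \ref{prop:insep} and Theorem \ref{thm:nowitness}, $F/K$ is separable for large $p$. Since $K$ is algebraically closed in $F$, the variety $X$ is geometrically integral.

Let $K'/K$ be any finite purely inseparable extension. We claim that, if $p$ is large in terms of $n$, $\eps$ and $\eta$, then every divisorial valuation satisfies
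\begin{equation}\label{eq:final}
\delta(v)\le(1+\eta)\,a(v).
\end{equation}
If not, scale $v$ so that $\delta(v)-a(v)=2$. Then $a(v)<2/\eta$. Let $S'$ be the closure of $K'S$, so that $S'_m=\{f\in F':f^Q\in S_{Qm}\}$ for a suitable power $Q$ of $p$. Put
\[U'^b_m=\{f\in S'_m:v(f)+m\,v(H)\ge b\},\qquad U^b_m=U'^b_m\cap F.\]
These are filtered series, and they are linearly bounded because $v$ is divisorial.

Take the operators $\phi\in\Phi_q$ of Lemma \ref{lem:pair}. By Lemmas \ref{lem:lift} and \ref{lem:closure}, $\phi'(S'_{qm-d})\subset S'_m$. For large $q$ we have
\[a_\phi(v)\le a(v)+1\le1+2/\eta,\qquad a_{\phi'}(v)=a_\phi(v)-\delta(v)\le-1.\]
As $v(H)\ge0$, it follows that $\phi$ has type $(d,-1-2/\eta)$ on $U$ and that $\phi'$ has type $(d,1)$ on $U'$. This is a witness of ratio $1+2/\eta$, contrary to Theorem \ref{thm:nowitness}. So \eqref{eq:final} holds.

Take $K'=K^{1/p}$ and $\eta=1/4$. A prime divisor $D\subset X$ has $a(D)\le1$, so $\delta(D)\le5/4<2-2/p$. By Lemma \ref{lem:different}, $X\otimes_KK^{1/p}$ is regular in codimension one. It is $S_2$ because $X$ is, and hence it is normal. So $X$ is geometrically normal \cite[\S2.1]{JW}. This proves Theorem \ref{main}.

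Since $X_{K'}$ is normal, Lemma \ref{lem:lift}(2) and (3) give $a(v;X_{K'},B_{K'})=a(v)-\delta(v)$ for every finite purely inseparable $K'/K$. A prime divisor over $X_{\ol K}$, together with a model on which it appears, is defined over a finite normal extension of $K$. That extension is separable over such a field $K'$, and separable base change preserves log discrepancies. So \eqref{eq:final} gives Theorem \ref{thm:disc}(1).

Finally, suppose that $a(E)\le1-\eta$ and $p>\eta^{-2}$. Then $\delta(E)\le1-\eta^2<1-1/p$, and Lemma \ref{lem:different} gives Theorem \ref{thm:disc}(2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:regular}]
Write $X=X_0\otimes_{K_0}K$ with $K_0$ finitely generated over $\mathbb F_p$. By flat descent $X_0$ is regular and $H^0(X_0,\cO_{X_0})=K_0$. Also $-K_{X_0}$ is nef. All log discrepancies of $X_0$ are at least $1$, so Theorem \ref{main} applies.
\end{proof}

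\begin{proof}[Proof of Corollary \ref{cor:fib}]
The generic fibre satisfies the hypotheses of Theorem \ref{main}. Geometric integrality and geometric normality spread out from the generic fibre to an open subset of $S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:alb}]
Let $\mathcal X\to S\to A$ be the Stein factorisation. By \cite[Theorem 1.3]{EP}, the Albanese morphism is surjective, and $S\to A$ is an isomorphism if $\mathcal X\to S$ is separable; this is also how the case of relative dimension two is deduced in \cite{WZ}. Now apply Corollary \ref{cor:fib}.
\end{proof}

\section{Examples}\label{sec:ex}

Let $k$ be a perfect field of characteristic $p$.

\begin{example}\label{ex:fermat}
The bound must grow with the dimension. Over $k(s_0,\dots,s_n)$, the hypersurface
\[s_0x_0^p+\dots+s_nx_n^p+x_{n+1}^p=0\]
in $\bP^{n+1}$ is regular and geometrically non-reduced \cite[\S8]{JW}. Its anticanonical divisor is nef when $p\le n+2$.
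\end{example}

\begin{example}
Negative log discrepancies cannot be allowed. Let $V$ be the curve obtained for $n=1$ in Example \ref{ex:fermat}. Let $X=\bP_V(\cO_V\oplus\omega_V)$, and let $\Sigma$ be the section with normal bundle $\omega_V^{-1}$. Then $K_X+2\Sigma\sim0$, and all log discrepancies of $(X,2\Sigma)$ are integers. But $X$ is geometrically non-reduced for every $p$.
\end{example}

\begin{example}\label{ex:eta}
Theorem \ref{thm:disc} fails for $\eta=0$. Let $K=k(t)$ with $p\ge5$, and let $P\subset\bP^1_K$ be the closed point $x^p=t$. The pair $(\bP^1_K,\frac2pP)$ is $\frac12$-lc, and its log canonical divisor has degree zero. The point $P$ has log discrepancy $1-2/p$ and is geometrically non-reduced. Over $\ol K$ the boundary becomes a single point with coefficient $2$, so the pair is not geometrically log canonical.
\end{example}

\end{document}
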